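\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\nm}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\KP}{KP}

\begin{document}

\title{Linear Forms, Hausdorff Dimension and Effectivization\\ on Self-Similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
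We prove a Jarn\'{\i}k--Besicovitch theorem for linear forms on self-similar sets, valid for every
exponent. Let $K$ be a planar self-similar set of dimension $\delta>1$, with the open set condition,
whose maps share one ratio and one irrational rotation. For every $w\geq2$, the points of $K$ with
Diophantine exponent $w$ form a set of Hausdorff dimension $\delta-1+3/(w+1)$, and Jarn\'{\i}k's
zero--infinity law holds on $K$ with an arbitrary inhomogeneous term. The divergence half of the law
holds on every homogeneous self-similar set of dimension greater than $1$ that satisfies the open set
condition and spans $\R^d$. The resulting lower bound for the points of exponent at least $w$ holds on
every planar self-similar set of dimension greater than $1$. When $K$ is computable, we also
determine all pairs of exponent and effective Hausdorff dimension that occur in $K$.

\medskip
\textbf{Keywords:} Diophantine approximation, self-similar sets, effective Hausdorff dimension

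\textbf{Mathematics Subject Classification (2020):} 11J83, 28A80, 03D32
\end{abstract}

The exponent $w(x)$ of a point $x\in\R^d$ measures how closely rational hyperplanes pass by $x$.
It is the supremum of the numbers $w$ such that
\[
0<|a\cdot x+a_0|<|a|^{-w}
\]
has infinitely many solutions $a\in\Z^d\setminus\{0\}$, $a_0\in\Z$. When $d=1$, the number $w(x)+1$
is the irrationality exponent. By Dirichlet's theorem, $w(x)\geq d$ off the rational hyperplanes.
For $w\geq d$, the points of exponent at least $w$ form a set of Hausdorff dimension
$d-1+(d+1)/(w+1)$. This is due to Jarn\'{\i}k and Besicovitch for $d=1$ and to Bovey and
Dodson~\cite{BoDo} in general. Dickinson and Velani~\cite{DV} proved the corresponding law for
Hausdorff measures.

There is a pointwise side to these results. The effective Hausdorff dimension of $x$ is the lower
limit, as $n\to\infty$, of $1/n$ times the least Kolmogorov complexity of a rational point within
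$2^{-n}$ of $x$; see \cite{DH,LM}. Calude and Staiger~\cite{CS} showed that for $d=1$ it is at most
$2/(w(x)+1)$. Becher, Reimann and Slaman~\cite{BRS} showed that no other relation holds. For each
permitted pair of exponent and dimension, they built a Cantor-like set that realizes the pair.

It is much harder to relate exponent and dimension inside a fractal that is given in advance.
Mahler~\cite{Ma} raised this problem for the middle-third Cantor set. Typical points of self-similar
sets are now well understood, through the work of Kleinbock, Lindenstrauss and Weiss~\cite{KLW} and
of B\'enard, He and Zhang~\cite{BHZ}. For the well approximable points, Pollington and
Velani~\cite{PV} gave general upper bounds, and Bugeaud and Durand~\cite{BuDu} conjectured an exact
formula for Mahler's set. Following Yu~\cite{Yu} and Chen~\cite{Ch}, He and Liao~\cite{HL} recently
proved that codimensions add for simultaneous approximation on self-similar sets, provided that the
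exponent is sufficiently close to Dirichlet's.

Here we treat linear forms on sets of dimension greater than $1$, and we reach all exponents.
Let $K\subset\R^d$ be the attractor of finitely many maps
\[
\varphi_j(x)=rAx+c_j,\qquad 0<r<1,\quad A\text{ orthogonal}.
\]
We call $K$ \emph{admissible} if the maps satisfy the open set condition, $K$ lies in no hyperplane,
and its dimension $\delta$ is greater than $1$. Let $\mu$ be the uniform self-similar measure on $K$.
We say that $K$ has \emph{thin slices} if, for each $\eps>0$, the $h$-neighbourhoods of hyperplanes
have measure $O(h^{1-\eps})$, uniformly.

By a theorem of Shmerkin~\cite{Sh}, an admissible planar set has thin slices whenever $A$ is a
rotation by an irrational multiple of $\pi$ (Lemma~\ref{l:T}). An example is the set of sums
$\sum_{n\geq1}z_n(2+\ii)^{-n}$ with $z_n\in\{\pm1,\pm\ii\}$, a missing-digit set of dimension
$\log16/\log5$. Products of such planar sets with a common ratio give examples in every even
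dimension. Put
\[
D(w)=\delta-1+\frac{d+1}{w+1}.
\]

\begin{theorem}\label{t:dim}
Let $K$ be admissible with thin slices. For every real $w\geq d$, the sets
$\{x\in K:w(x)=w\}$ and $\{x\in K:w(x)\geq w\}$ have Hausdorff dimension $D(w)$.
\end{theorem}

This follows from a zero--infinity law. Given $\theta\in\R$ and a non-increasing function
$\psi:[1,\infty)\to(0,\infty)$, let $W(\psi,\theta)$ be the set of $x$ such that
$\|a\cdot x+\theta\|<\psi(|a|)$ for infinitely many $a\in\Z^d\setminus\{0\}$. Here $\|\cdot\|$ is
the distance to $\Z$.

\begin{theorem}\label{t:law}
Let $K$ be admissible, let $\delta-1<s<\delta$, and consider the series
\begin{equation}\label{e:series}
\sum_{H\geq1}H^d\Big(\frac{\psi(H)}H\Big)^{s-\delta+1}.
\end{equation}
If it diverges, then $\cH^s(K\cap W(\psi,\theta))=\infty$, even after countably many hyperplanes are
removed. If it converges and $K$ has thin slices, then $\cH^s(K\cap W(\psi,\theta))=0$.
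\end{theorem}

The divergence half covers the Sierpi\'nski carpet, the square of the middle-third Cantor set, and
all their similar copies. In the plane it gives a bound with no assumption on ratios, rotations or
separation.

\begin{corollary}\label{c:plane}
Let $K\subset\R^2$ be any self-similar set of Hausdorff dimension $\delta>1$, and let $w\geq2$.
The points of $K$ that lie on no rational line and have exponent at least $w$ form a set of
Hausdorff dimension at least $\delta-1+3/(w+1)$.
\end{corollary}

Finally, the inequality of \cite{CS} and the independence theorem of \cite{BRS} have exact
counterparts inside $K$.

\begin{theorem}\label{t:eff}
Let $K$ be admissible with thin slices, and let $r$, $A$ and the $c_j$ be computable. Let $w\geq d$
and $b\geq0$ be real numbers. Then $K$ contains a point of exponent $w$ and effective Hausdorff
dimension $b$ if and only if $b\leq D(w)$.
\end{theorem}

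The upper bounds need some hypothesis on slices. The Sierpi\'nski carpet contains a vertical segment
over a Liouville number, while $D(w)<1$ for large $w$. We make no claim about simultaneous
approximation, and our method does not apply to the conjecture of Bugeaud and Durand.

The difficulty is that a hyperplane of height $H$ must be followed down to the scale $H^{-w-1}$,
far below the spacing $H^{-d-1}$ of such hyperplanes. Theorems about almost every slice say nothing
about these countably many slices. We prove that, for most normal directions near a suitable
invariant set, the fine oscillations of \emph{all} the parallel slices are small. The estimate is
stable enough to be applied at rational normals (Lemma~\ref{l:Theta}).

The proof starts from Shmerkin's theorem. Its central step, Lemma~\ref{l:step}, shows that a lack of
cancellation at one scale determines further digits of the normal. That principle goes back to the
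argument of Erd\H{o}s and Kahane~\cite{Ka}. For the regularity of projections of self-similar
measures see \cite{SS,ARW,JS}, and for a related use of non-concentration at all scales see
Orponen and Shmerkin~\cite{OS}. The passage to Hausdorff measure follows the ideas of
ubiquity~\cite{BDV} and of large intersections~\cite{Fa}.

\section{Self-Similar Sets and Their Slices}

From now on $K$ is admissible, and $\zeta=\delta-1>0$. For a word $\sigma=j_1\dots j_n$ put
$\varphi_\sigma=\varphi_{j_1}\circ\dots\circ\varphi_{j_n}$, $K_\sigma=\varphi_\sigma(K)$ and
$c_\sigma=\varphi_\sigma(0)$, and let $\mu_\sigma$ be the image of $\mu$ under $\varphi_\sigma$.
There are $r^{-n\delta}$ words of length $n$, and $\mu$ is the average of their measures
$\mu_\sigma$. We write $\pi$ for the coding map from infinite words onto $K$.

Fix $B\geq1$ with $|x|\leq B/2$ on $K$, so that $|c_\sigma|\leq B$. The open set condition gives
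$|c_\sigma-c_\tau|\gg r^n$ for distinct words of length $n$. Hence a set of diameter $O(r^n)$ meets
$O(1)$ of the corresponding sets $K_\sigma$.

We identify an affine function $\ell(x)=u\cdot x+t$ with the point $(u,t)\in\R^{d+1}$. Then
\[
\ell\circ\varphi_\sigma=\big(r^nA^{-n}u,\ \ell(c_\sigma)\big)\qquad(|\sigma|=n).
\]
The \emph{slab} $S(\ell,h)=\{x:|\ell(x)|\leq h|u|\}$ has \emph{normal} $u\neq0$ and \emph{width} $h$.

Since $K$ contains $d+1$ affinely independent points, there are $k_0$ and $c>0$ such that every
hyperplane is at distance more than $c$ from some $K_\sigma$ with $|\sigma|=k_0$. Iterating this, we
obtain $\alpha>0$ such that
\begin{equation}\label{e:decay}
\mu(S(\ell,h))\ll h^\alpha\qquad\text{for all slabs.}
\end{equation}

\subsection{Directions in Which Slabs Are Thin}

Let $G$ be the compact abelian group generated by $A$, and let $u_0$ be a unit vector. For $Y\in G$,
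let $\mu_Y$ be the image of $\mu$ under $x\mapsto Yu_0\cdot x$. It has no atoms, by \eqref{e:decay}.
We use the following case of \cite[Theorem~1.11]{Sh}, for the model driven by translation by $A^{-1}$
on $G$.

\begin{quote}
Suppose that for Haar almost every $Y$ there is $C$ such that, for all large $n$, the numbers
$Yu_0\cdot c_\sigma$ with $|\sigma|=n$ are pairwise at least $r^{Cn}$ apart. Then for every $q>1$,
uniformly in $Y\in G$,
\[
\sum_J\mu_Y(J)^q=2^{-m(q-1)(\min(\delta,1)+o(1))},
\]
where $J$ runs over the dyadic intervals of length $2^{-m}$.
\end{quote}

\begin{lemma}\label{l:T}
There is a non-empty compact $A$-invariant set $T$ of unit vectors with the following property. For
every $\eps\in(0,1)$, the bound $\mu(S(\ell,h))\ll h^{1-\eps}$ holds for all slabs whose unit normal
lies in some neighbourhood of $T$. If $d=2$ and $A$ is an irrational rotation, then $K$ has thin
slices.
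\end{lemma}

\begin{proof}
The unit vectors $u$ with $|u\cdot(c_\sigma-c_\tau)|<r^{Cn}$ for two distinct words of length $n$
have measure $O(r^{n(C-1-2\delta)})$. By the Borel--Cantelli lemma and Fubini's theorem, almost
every $u_0$ satisfies the hypothesis above. Fix one and let $T=Gu_0$. Taking $q$ large, we get
$\mu(S(\ell,h))\ll h^{1-\eps/2}$ for all normals in $T$. For an irrational rotation of the plane,
$T$ is the whole circle.

Let $n$ be large, and let $m(h)$ be the supremum of $\mu(S(\ell,h))$ over the unit normals within
$r^n$ of $T$. This set of normals is $A$-invariant. If $h\leq r^n$, the sets $K_\sigma$ with
$|\sigma|=n$ that meet such a slab lie in a slab of width $O(r^n)$ with normal in $T$. Their
proportion is therefore at most $r^{n(1-\eps)}$. So $m(h)\leq r^{n(1-\eps)}m(h/r^n)$, and iteration
gives $m(h)\ll h^{1-\eps}$.
\end{proof}

\begin{definition}
Fix $T$ as in Lemma~\ref{l:T}, taking the whole sphere if $K$ has thin slices. A \emph{cone} is an
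open subset of $\R^d\setminus\{0\}$ that contains $T$ and is invariant under $A^{\pm1}$ and under
positive dilations. It is \emph{$\eps$-thin} if $\mu(S(\ell,h))\ll h^{1-\eps}$ for all normals in it.
\end{definition}

There are $\eps$-thin cones for every $\eps$. Finite intersections of cones are cones, and every cone
contains the closure in $\R^d\setminus\{0\}$ of a cone. If $K$ has thin slices, the only cone is
$\R^d\setminus\{0\}$.

Let the normal of $\ell$ lie in an $\eps$-thin cone. Since $K_\sigma$ is within $Br^n$ of $c_\sigma$,
\begin{equation}\label{e:count}
\#\{\sigma:|\sigma|=n,\ c_\sigma\in S(\ell,h)\}\ll r^{-n\delta}(h+r^n)^{1-\eps}.
\end{equation}
Moreover, if $E$ has diameter at most $\rho\in[r^n,1]$ and $C$ is fixed, then
\begin{equation}\label{e:local}
\#\{\sigma:|\sigma|=n,\ c_\sigma\in E\cap S(\ell,Cr^n)\}\ll(\rho r^{-n})^{\zeta+\eps}.
\end{equation}
Indeed, if $r^k\asymp\rho$ and $k\leq n$, these words have $O(1)$ prefixes $\tau$ of length $k$, and
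\eqref{e:count} applies to each $\ell\circ\varphi_\tau$.

\subsection{Cancellation along a Slice}

We use the Fourier transform $\hat f(\xi)=\int f(y)e^{-\ii\xi\cdot y}dy$. For $0<\kappa\leq1/2$, let
$\cB$ be the class of bounded continuous functions $f(u,t)$ whose Fourier transform is supported in
\[
\{(\xi_u,\xi_t):|\xi_u|\leq4B,\ |\xi_t-1|\leq\kappa\}.
\]
For $f\in\cB$ put
\[
f^*(\ell)=\sup_{|\ell'-\ell|\leq1}
\Big(|\nabla f(\ell')|+\kappa^{-1}|\partial_tf(\ell')-\ii f(\ell')|\Big).
\]
Every $f\in\cB$ is reproduced by convolution with $\chi_1(u)\,\kappa\chi_2(\kappa t)e^{\ii t}$, for
suitable Schwartz functions $\chi_1,\chi_2$ that do not depend on $\kappa$. Differentiating this
kernel gives $f^*\leq|f|*k$ with $k\geq0$ and $\int k\leq A_0$, where $A_0\geq1$ depends only on $d$
and $B$. We fix $\kappa=1/(16A_0)$.

\begin{definition}
Given $R\geq2$ and $p\geq1$, partition $\R^{d+1}$ into a grid of cubes $Q$ of side
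$\vartheta=\kappa/(4dBR)$. For a function $f$ on $\R^{d+1}$, define the norm
\[
\nm f=\Big(\sum_Q\sup_Q|f|^p\Big)^{1/p}.
\]
\end{definition}

A translation multiplies $\nm f^p$ by at most $2^{d+1}$. By Minkowski's inequality,
\begin{equation}\label{e:bern}
\nm{f^*}^p\leq2^{d+1}A_0^p\,\nm f^p\qquad(f\in\cB).
\end{equation}

\begin{lemma}\label{l:step}
There is $C_0$, depending only on $d$ and $B$, such that the following holds whenever $p$ is large
enough in terms of $R$ and $n_0$. Let $n\leq n_0$. For $1\leq j\leq n$ let $f_j\in\cB$ and
$\phi_j(x)=R^{-1}A'x+y_j$, where $A'$ is orthogonal and $|y_j|\leq B$. Put
$\rho=\min(1,\diam\{y_1,\dots,y_n\})$. Then $F(\ell)=\frac1n\sum_jf_j(\ell\circ\phi_j)$ belongs to
$\cB$, and
\[
\nm F^p\leq C_0R^{d-1}\min(R,1/\rho)\cdot\frac1n\sum_j\nm{f_j}^p.
\]
\end{lemma}

\begin{proof}
In this proof, implied constants depend only on $d$ and $B$. Write $\ell_j=\ell\circ\phi_j$. This
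substitution sends a frequency $(\xi_u,\xi_t)$ to $(R^{-1}A'\xi_u+\xi_ty_j,\xi_t)$, so $F\in\cB$. The
preimage of a cube under $\ell\mapsto\ell_j$ meets $O(R^d)$ cubes. Hence the substitution multiplies
$\nm\cdot^p$ by $O(R^d)$.

Call $\ell$ \emph{aligned} if $F(\ell)\neq0$ and, for all $j$,
\begin{equation}\label{e:aligned}
|f_j(\ell_j)-F(\ell)|\leq\vartheta|F(\ell)|,\qquad f_j^*(\ell_j)\leq4A_0|F(\ell)|.
\end{equation}
If the first inequality fails for some $j$, then the strict convexity of the disc gives
$|F(\ell)|\leq(1-c)\max_j|f_j(\ell_j)|$, where $c>0$ depends only on $\vartheta$ and $n_0$. If the
second fails, then $|F(\ell)|\leq\max_jf_j^*(\ell_j)/(4A_0)$. By \eqref{e:bern}, the points that are
not aligned contribute to $\nm F^p$ at most
\[
O(R^d)\big((1-c)^p+4^{-p}\big)\sum_j\nm{f_j}^p.
\]
For large $p$ this is at most $\frac1n\sum_j\nm{f_j}^p$.

At aligned points we use $|F(\ell)|^p\leq\frac1n\sum_k|f_k(\ell_k)|^p$. It then suffices to prove the
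following for each $k$ and each cube $Q$: the aligned points $\ell$ with $\ell_k\in Q$ occupy
$O(R^{d-1}\min(R,1/\rho))$ cubes.

Let $\ell$ and $\ell'$ be two such points. Let $\Delta=\ell'-\ell$, let $v$ be its linear part, and put
$z=F(\ell)$. Then $|v|\leq\sqrt d\,\vartheta R$ and $|\Delta(y_k)|\leq\vartheta$. For every $j$, the
vector
\[
\ell'_j-\ell_j=\big(R^{-1}A'^{-1}v,\ \Delta(y_j)\big)
\]
therefore has length at most $4dBR\vartheta=\kappa$. On the segment from $\ell_j$ to $\ell_j'$,
\eqref{e:aligned} gives
\[
|\nabla f_j|\leq4A_0|z|,\qquad|f_j-z|\leq(\vartheta+\tfrac14)|z|,\qquad
|\partial_tf_j-\ii f_j|\leq\tfrac14|z|.
\]
So $|\partial_tf_j-\ii z|\leq\frac34|z|$ there. Integrating along the segment,
\begin{equation}\label{e:phase}
|f_j(\ell'_j)-f_j(\ell_j)|\geq\big(\tfrac14|\Delta(y_j)|-O(\vartheta)\big)|z|.
\end{equation}
On the other hand, $|f_k(\ell'_k)-f_k(\ell_k)|\ll\vartheta|z|$, because both arguments lie in $Q$.
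As $\ell$ and $\ell'$ are aligned, it follows that $|F(\ell')|\ll|z|$, and then that the left side of
\eqref{e:phase} is $O(\vartheta|z|)$. Hence $\Delta(y_j)=O(\vartheta)$ for every $j$.

Thus $|v|\ll\vartheta R$, and if $\rho>0$ the component of $v$ along a longest difference
$y_j-y_{j'}$ is $O(\vartheta/\rho)$. The constant term of $\Delta$ is $-v\cdot y_k+O(\vartheta)$. For
fixed $\ell$, this confines $\ell'$ to the required number of cubes.
\end{proof}

We now fix the parameters. Put
\[
\gamma=\frac{\zeta}{12\delta},\qquad\eps_1=\frac{\min(\zeta,1)\gamma^2}{36},
\]
and let $U_1$ be an $\eps_1$-thin cone. Let $R=r^{-L}$, and call a word of length $L$ a \emph{block}.
By \eqref{e:count} and \eqref{e:local}, we can choose $L$ so large that the following hold.
\begin{itemize}
\item $R\geq2$, $C_0\leq R^{\gamma/3}$ and $2(\delta\log_2R+1)\leq R^{\eps_1}$.
\item A slab of width $11dB/R$ with normal in $U_1$ contains $c_\sigma$ for at most
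$R^{\zeta+2\eps_1}$ blocks $\sigma$. A subset of it of diameter at most $R^{-\gamma/3}$ does so for at
most $R^{\zeta+2\eps_1-\zeta\gamma/3}$ blocks.
\end{itemize}
Then we fix $p\geq1/\eps_1$ such that Lemma~\ref{l:step} holds with $n_0=R^\delta$.

\begin{lemma}\label{l:tree}
Let $\Lambda=R^M$. Let $Z$ be a set of words made of $M$ blocks, such that the points $c_\sigma$,
$\sigma\in Z$, lie in a slab of width $10dB/\Lambda$ with normal in $U_1$. Then for $f\in\cB$, the
function $F(\ell)=\sum_{\sigma\in Z}f(\ell\circ\varphi_\sigma)$ satisfies
\[
\nm F\leq(\#Z+\Lambda^\zeta)\,\Lambda^{(d-1+\gamma)/p}\,\nm f.
\]
\end{lemma}

\begin{proof}
View a set of such words as a tree of height $M$. Call it \emph{uniform} if the number of children of
a node depends only on its level. Work upward from the leaves, and at each level keep the most
popular dyadic range for the number of children and trim to a power of $2$. This shows that every
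set has a uniform subset of relative size at least $(2(\delta\log_2R+1))^{-M}\geq\Lambda^{-\eps_1}$.
So $Z$ is a disjoint union of uniform sets of size at least $\Lambda^{\zeta-2\eps_1}$ and of a
remainder of size at most $\Lambda^{\zeta-\eps_1}$.

By Lemma~\ref{l:step} with $n=1$, the remainder contributes at most
\[
\Lambda^{\zeta-\eps_1}(C_0R^d)^{M/p}\nm f\leq\Lambda^{\zeta}\Lambda^{(d-1+\gamma)/p}\nm f.
\]

Let $Z'$ be one of the uniform sets. If $\tau$ is a node and $\ell_0$ defines the given slab, then
each block $\sigma$ following $\tau$ has $c_\sigma\in S(\ell_0\circ\varphi_\tau,11dB/R)$. Hence all
branching numbers are at most $R^{\zeta+2\eps_1}$. Their product is at least
$R^{M(\zeta-2\eps_1)}$. So the number of levels where the branching number is at most
$R^{\zeta+2\eps_1-\zeta\gamma/3}$ does not exceed $12\eps_1M/(\zeta\gamma)\leq\gamma M/3$. At every
node of the other levels, Lemma~\ref{l:step} applies with $\rho\geq R^{-\gamma/3}$.

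Apply that lemma level by level, from the leaves to the root. The average $F'$ of
$f(\ell\circ\varphi_\sigma)$ over $\sigma\in Z'$ satisfies
\[
\nm{F'}^p\leq C_0^M\,R^{M(d-1+\gamma/3)}R^{\gamma M/3}\nm f^p\leq\Lambda^{d-1+\gamma}\nm f^p.
\]
The triangle inequality completes the proof.
\end{proof}

\subsection{The Measure of a Thin Slab}

Let $\Phi$ be a real even Schwartz function with $\hat\Phi=1$ on $[-1+\kappa,1-\kappa]$ and
$\hat\Phi=0$ outside $[-1-\kappa,1+\kappa]$. Define $\omega$ by $\hat\omega(\xi)=-\xi\hat\Phi'(\xi)$
for $\xi>0$ and $\hat\omega(\xi)=0$ otherwise. Put
\[
P_\lambda(\ell)=\lambda\int\Phi(\lambda\ell)\,d\mu,\qquad g(\ell)=\int\omega(\ell)\,d\mu,\qquad
\Gamma(u)=\sup_t|u|\Big(1+\frac{|t|}{|u|}\Big)^2|g(u,t)|.
\]
Thus $P_\lambda$ is the density of a projection of $\mu$, smoothed at scale $1/\lambda$. We have
$\partial_\lambda P_\lambda(\ell)=2\operatorname{Re}g(\lambda\ell)$. So for $X\leq\lambda$,
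\begin{equation}\label{e:LP}
|P_\lambda(u,t)-P_X(u,t)|\leq\frac2{|u|}\Big(1+\frac{|t|}{|u|}\Big)^{-2}
\int_X^\lambda\Gamma(yu)\frac{dy}y.
\end{equation}
The function $g$ belongs to $\cB$, and its frequencies satisfy $|\xi_u|\leq B$. For every $k$,
\begin{equation}\label{e:tail}
|g(u,t)|\ll_k(1+|t|)^{-k}\qquad\text{if }|t|\geq B|u|.
\end{equation}
On an $\eps$-thin cone, $\Gamma(u)\ll|u|^\eps$ for $|u|\geq1$. The next lemma replaces this loss by a
gain on average. Put $\Gamma^*(u)=\sup_{|v-u|\leq1}\Gamma(v)$.

\begin{lemma}\label{l:gain}
There are a cone $U'$ and $\eta>0$ such that, for $X\geq2$,
\[
\int_{u\in U',\ X\leq|u|\leq2X}\Gamma^*(u)\,du\ll X^{d-\eta}.
\]
\end{lemma}

\begin{proof}
Let $\eps=\gamma/(2p)$ and let $U\subset U_1$ be an $\eps$-thin cone. Choose a cone $U'$ such that
the compact set $V=\{u\in\overline{U'}:1\leq|u|\leq2\}$ lies in $U$. Put
\[
V(X)=\{u:\dist(u,XV)\leq X/\log X\},\qquad E(X)=\nm{g\,1_{V(X)\times\R}}^p.
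\]
For large $X$, the set $V(X)$ lies in $U\cap\{X/2\leq|u|\leq3X\}$. We call a quantity
\emph{negligible} if it is $O(X^{-k})$ for every $k$.

\medskip\noindent\emph{Step 1.} We show that
\begin{equation}\label{e:E}
E(X)\ll X^{d+2\gamma-p}.
\end{equation}
Let $\Lambda=R^M$, and let $X$ be large in terms of $M$. By \eqref{e:tail}, the region
$|t|>3B\Lambda X$ makes a negligible contribution to $E(\Lambda X)$. Cut the remaining region into
pieces $\Omega\times J$ by a grid of side $X$. There are $O(\Lambda)$ intervals $J$.

Fix a piece and a point $\ell_0$ in it. Let $Z$ be the set of words of $M$ blocks with
$|\ell_0(c_\sigma)|\leq5dBX$. It satisfies the hypothesis of Lemma~\ref{l:tree}, and
$\#Z\ll\Lambda^{\zeta+\eps}$ by \eqref{e:count}.

Let $\Omega'=\Lambda^{-1}A^{-LM}\Omega$. Define $\chi_\Omega(u)$ by convolving the indicator of the
$\sqrt X$-neighbourhood of $\Omega'$ with a fixed non-negative Schwartz function of integral $1$ and
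frequencies in the unit ball. Then $\chi_\Omega g\in\cB$, and $1-\chi_\Omega$ is negligible on
$\Omega'$. By self-similarity and \eqref{e:tail}, on the piece we have
\[
g(\ell)=\Lambda^{-\delta}\sum_{\sigma\in Z}(\chi_\Omega g)(\ell\circ\varphi_\sigma)
\]
up to a negligible error. Up to another such error, Lemma~\ref{l:tree} gives
\[
\nm{g\,1_{\Omega\times J}}\ll\Lambda^{\eps-1}\Lambda^{(d-1+\gamma)/p}\nm{\chi_\Omega g}.
\]
The $3\sqrt X$-neighbourhoods of the sets $\Omega'$ lie in $V(X)$ and have bounded overlap. The part
of $\chi_\Omega g$ where $\dist(u,\Omega')>2\sqrt X$ has negligible norm. So
$\sum_\Omega\nm{\chi_\Omega g}^p$ is $O(E(X))$ plus a negligible term. Summing over the pieces,
\[
E(\Lambda X)\leq C^p\Lambda^{d+\gamma+p\eps-p}E(X)+O_M(X^{-p}),
\]
where $C$ does not depend on $M$. Fix $M$ with $C^p\leq\Lambda^{\gamma/2}$. The coefficient of $E(X)$
is then at most $\Lambda^{d+2\gamma-p}$. Since $E$ is bounded on compact subsets of $(1,\infty)$,
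iteration proves \eqref{e:E}.

\medskip\noindent\emph{Step 2.} We pass to the supremum over $t$. Choose $n$ with
$Y=r^{-n}\asymp X^{1/(4\delta)}$. Call $u\in XV$ \emph{separating} if
$|u\cdot(c_\sigma-c_\tau)|\geq3B$ for all distinct words of length $n$. The other $u\in XV$ have
measure $O(Y^{2\delta+1}X^{d-1})=O(X^{d-1/4})$. They contribute $O(X^{d-1/4+\eps})$ to the integral.

For $u\in XV$, let $e(u)$ be the sum of those terms of $E(X/Y)$ whose cubes have a point with linear
part within distance $1$ of $r^nA^{-n}u$. By \eqref{e:E}, the mean of $e$ over $XV$ is
$O((X/Y)^{2\gamma-p})$.

Let $u$ be separating, let $|v-u|\leq1$, and let $\ell=(v,t)$. In the sum
$g(\ell)=Y^{-\delta}\sum_{|\sigma|=n}g(\ell\circ\varphi_\sigma)$, all but $O(Y^{\zeta+\eps})$ terms
are negligible, by \eqref{e:count} and \eqref{e:tail}. The constant terms $\ell(c_\sigma)$ are at
least $1$ apart, so the points $\ell\circ\varphi_\sigma$ lie in distinct cubes. H\"older's inequality
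gives
\[
|g(\ell)|\ll Y^{-\delta}\,Y^{(\zeta+\eps)(1-1/p)}e(u)^{1/p}+X^{-2}.
\]
Together with \eqref{e:tail}, this yields
$\Gamma^*(u)\ll Y^{\eps-\zeta/p}(X/Y)e(u)^{1/p}+X^{-1}$. Now $Y^\zeta\asymp X^{3\gamma}$. By Jensen's
inequality, the separating $u$ contribute $O(X^{d+\eps-3\gamma/p+2\gamma/p})=O(X^{d-\eps})$. We take
$\eta=\eps$.
\end{proof}

The set of bad normals at scale $1/\lambda$ can be located with a precision much coarser than
$1/\lambda$. This is what allows us to handle rational normals.

\begin{lemma}\label{l:Theta}
Let $N\geq1$ and put
\[
\Theta_X(u)=\int_X^\infty\ \sup_{|v-u|\leq\lambda^{-1/N}}\Gamma(\lambda v)\,\frac{d\lambda}\lambda.
\]
There is a cone $U$ such that the integral of $\Theta_X$ over $\{u\in U:1/2\leq|u|\leq3\}$ tends to
$0$ as $X\to\infty$.
\end{lemma}

\begin{proof}
Let $\eps=\eta/(2N)$ and let $U''$ be an $\eps$-thin cone. For $u\in U''$, $n\geq0$ and
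$u'=r^nA^{-n}u$, we claim that
\begin{equation}\label{e:ampl}
\Gamma(u)\ll r^{-n\eps}\,\Gamma(u').
\end{equation}
Indeed, for $\ell=(u,t)$, self-similarity gives
\[
|g(\ell)|\leq\frac{\Gamma(u')}{|u'|}\cdot r^{n\delta}\sum_{|\sigma|=n}
\Big(1+\frac{|\ell(c_\sigma)|}{|u'|}\Big)^{-2}.
\]
The average on the right is $O(r^{n(1-\eps)})$, by \eqref{e:count} with $h=2^jr^n$, $j\geq0$. If
$|t|\geq2B|u|$, it is also $O(|u'|^2/t^2)$. These two bounds prove \eqref{e:ampl}.

Let $U$ be a cone whose closure in $\R^d\setminus\{0\}$ lies in $U'\cap U''$. For large $\lambda$,
choose $n$ with $r\lambda^{1/N}<r^n\lambda\leq\lambda^{1/N}$. For $u$ in the region of integration,
\eqref{e:ampl} bounds the supremum by $O(\lambda^\eps\Gamma^*(r^n\lambda A^{-n}u))$. By
Lemma~\ref{l:gain}, its integral in $u$ is $O(\lambda^{\eps-\eta/N})=O(\lambda^{-\eps})$.
\end{proof}

We use $\Theta_X$ through the following immediate consequence of its definition:
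\begin{equation}\label{e:use}
\int_X^\lambda\Gamma(yv)\frac{dy}y\leq\Theta_X(u)\qquad
\text{if }X\leq\lambda\text{ and }|v-u|\leq\lambda^{-1/N}.
\end{equation}

\begin{lemma}\label{l:slab}
There are constants $c_1,C_1,C_2>0$ such that the following hold for $\ell=(u,t)$.
\begin{itemize}
\item[(i)] If $|u|\geq1$ and $\lambda\geq1$, then
\[
\lambda\,\mu\{x:\|\ell(x)\|\leq1/\lambda\}\ll1+\int_1^\lambda\Gamma(yu)\frac{dy}y.
\]
\item[(ii)] If $1\leq|u|\leq2$ and $1\leq X\leq\lambda$, then
\[
\lambda\,\mu\{x:|\ell(x)|\leq C_1/\lambda\}\geq
c_1P_X(\ell)-C_2\frac{X^2}\lambda-C_2\int_X^\lambda\Gamma(yu)\frac{dy}y.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $k$ is a Schwartz function with frequencies in $[-1/2,1/2]$, then $k*\Phi=k$. Hence
\begin{equation}\label{e:repr}
\lambda\int k(\lambda\ell)\,d\mu=\int k(y)P_\lambda(u,t-y/\lambda)\,dy.
\end{equation}
Choose such a $k\geq0$ with $k\geq1$ on $[-1,1]$. Poisson summation gives
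$\sum_{m\in\Z}P_1(u,t+m)=1$ for all $t$. Sum \eqref{e:repr} over the functions $\ell+m$ and apply
\eqref{e:LP} with $X=1$. This proves (i).

For (ii), use \eqref{e:repr} with $(1-y^2/C_1^2)k(y)/\sup k$ in place of $k$. This function is at most
the indicator of $[-C_1,C_1]$, and its integral $c_1$ is positive if $C_1$ is large. Replace
$P_\lambda$ by $P_X$ using \eqref{e:LP}, and note that $|\partial_tP_X|\ll X^2$.
\end{proof}

\section{Hausdorff Dimension and the Exponent of a Linear Form}

We first count the pieces of $K$ that lie near rational hyperplanes.

\begin{lemma}\label{l:cover}
Suppose that $K$ has thin slices, and fix $C,N\geq1$. Let $H$ be large and
$H^{-N}\leq r^n\leq H^{-2}$. Then there are $O(H^{d+1}r^{-n\zeta})$ words $\sigma$ of length $n$ such
that $\|a\cdot c_\sigma+\theta\|\leq CHr^n$ for some $a\in\Z^d$ with $H\leq|a|\leq2H$.
\end{lemma}

\begin{proof}
For such $\sigma$ and $a$, we have $\|a\cdot x+\theta\|\leq(C+B)Hr^n$ on $K_\sigma$. By
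Lemma~\ref{l:slab}(i), the proportion of words that arise from a given $a$ is
\[
\ll Hr^n\Big(1+\int_H^{H^N}\Gamma(ya/H)\frac{dy}y\Big).
\]
Define $\Theta$ with the parameter $N$. By \eqref{e:use}, the integral is at most $\Theta_H(u)$ for
every $u$ within $1/(2H)$ of $a/H$. These balls have disjoint interiors. By Lemma~\ref{l:Theta}, the
integrals therefore sum to $o(H^d)$. The total proportion is $O(H^{d+1}r^n)$.
\end{proof}

For the lower bound we need many rational hyperplanes in a prescribed position. The next lemma is
the simplex argument of Davenport and Schmidt, used as in \cite{PV}.

\begin{lemma}\label{l:reg}
There is $\Xi>0$ with the following property. Call $x$ \emph{$Y$-regular} if for every
$(y,y_0)\in\R^d\times\R$ there is $(a,a_0)\in\Z^d\times\Z$ with
\[
|a-y|\leq Y,\qquad|a\cdot x+a_0-y_0|\leq\Xi Y^{-d}.
\]
Then for each word $\sigma$ and all large $Y$, the $Y$-regular points have $\mu_\sigma$-measure at
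least $3/4$.
\end{lemma}

\begin{proof}
The covering radius of a lattice in $\R^{d+1}$, multiplied by the length of a shortest non-zero
vector of its dual, is at most a constant $C=C(d)$ \cite[Chapter~XI]{Ca}. Apply this to the lattice
of vectors $(a/Y,\ (a\cdot x+a_0)Y^d/\Xi)$. If $Y>C$ and $x$ is not $Y$-regular, we obtain an integer
$q$ and $z\in\Z^d$ with
\[
1\leq q\leq CY^d/\Xi,\qquad|x-z/q|\leq C/(Yq).
\]
Consider the range $Q\leq q<2Q$, where $Q$ is a power of $2$. A non-degenerate simplex with vertices
$z/q$ in this range has volume $\gg Q^{-d-1}$. So there is $c>0$ such that those of the points $z/q$
in any ball of radius $cQ^{-1-1/d}$ lie on one hyperplane.

Let $m\geq|\sigma|$ be least with $Br^m\leq cQ^{-1-1/d}/2$. If $\Xi$ is large, then in each $K_\tau$
with $|\tau|=m$, the points $x$ arising from this range lie in one slab of width $C/(YQ)$. If
$m>|\sigma|$, then \eqref{e:decay} bounds their total $\mu_\sigma$-measure by
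$O((Q^{1/d}/Y)^\alpha)$. These bounds sum to $O(\Xi^{-\alpha/d})$, uniformly in $\sigma$. The finitely
many $Q$ with $m=|\sigma|$ contribute $O_\sigma(Y^{-\alpha})$.
\end{proof}

\begin{lemma}\label{l:ubiq}
Let $\theta\in\R$, $N'\geq2$ and $\eps\in(0,1)$. There are $c,C>0$ and an $\eps$-thin cone $U$ such
that the following holds, with $H_n=Cr^{-n/(d+1)}$. Let $\sigma$ be a word and let $n$ be large in
terms of $\sigma$. Then at least half of the extensions $\tau$ of $\sigma$ of length $n$ admit a
function $\ell_\tau(x)=a\cdot x+a_0+\theta$, with $a\in\Z^d\cap U$, $a_0\in\Z$ and
$H_n\leq|a|\leq2H_n$, for which
\[
\mu_\tau(S(\ell_\tau,h))\geq c\,h/r^n\qquad\text{whenever }r^{nN'}\leq h\leq cr^n.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:Theta} with $N=(d+2)N'$, and shrink its cone $U$ so that it is $\eps$-thin. Put
$c_3=1/(8B)$. Fix $X$ so large that
\[
\cG=\{u\in U:1<|u|<2,\ C_2\Theta_X(u)<c_1c_3/4\}
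\]
has positive measure, and so large that $\int_{-2B}^{2B}P_X(u,t)\,dt>1/2$ for all $|u|\leq2$. Let
$u_0\in\cG$ be a density point of $\cG$. There is $t_0\in[-2B,2B]$ with $P_X(u_0,t_0)>c_3$.

Write $\mathbb B(\beta)$ for the closed ball of radius $\beta$ about $u_0$. Fix $\beta_0\in(0,1)$ such
that $P_X>c_3$ on $\mathbb B(\beta_0)\times[t_0-\beta_0,t_0+\beta_0]$ and
$\mathbb B(2\beta_0)\subset U\cap\{1<|u|<2\}$. Let $\beta\leq\beta_0/B$ be small, and define $H=H_n$ by
\[
\Xi(\beta H)^{-d}=\beta_0Hr^n/2.
\]

By Lemma~\ref{l:reg}, for at least three quarters of the words $\tau$, the set $K_\tau$ contains a
$\beta H$-regular point $x=\varphi_\tau(x')$. For each of them, choose $\ell_\tau$ with
\[
|a-HA^nu_0|\leq\beta H,\qquad|\ell_\tau(x)-Hr^n(u_0\cdot x'+t_0)|\leq\beta_0Hr^n/2.
\]
Then $\ell_\tau\circ\varphi_\tau=Hr^n(v,t)$, where $v=A^{-n}a/H\in\mathbb B(\beta)$ and
$|t-t_0|\leq\beta_0$.

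Call a vector $a\in\Z^d$ with $v\in\mathbb B(\beta)$ \emph{bad} if $\dist(v,\cG)>1/H$. There are
$O(H^d|\mathbb B(2\beta)\setminus\cG|)$ bad vectors. If $\tau$ uses $a$, then
$\|a\cdot y+\theta\|\leq4BHr^n$ for $y\in K_\tau$. Put $k=|\sigma|$. By Lemma~\ref{l:slab}(i), applied
after composing with $\varphi_\sigma$, the proportion of words $\tau$ that use $a$ is
\[
\ll Hr^n\Big(1+\int_{r^kH}^{r^{-n}}\Gamma(yA^{-k}a/H)\frac{dy}y\Big).
\]
We have $1/H\leq r^{n/N}$ for large $n$, and the balls of radius $1/(2H)$ about the points $A^{-k}a/H$
lie in $U\cap\{1<|u|<2\}$. As in Lemma~\ref{l:cover}, the integrals sum to $o(H^d)$. So the proportion
of words $\tau$ that use a bad vector is
\[
\ll H^{d+1}r^n\big(|\mathbb B(2\beta)\setminus\cG|+o(1)\big)
=\frac{2\Xi}{\beta_0}\cdot\frac{|\mathbb B(2\beta)\setminus\cG|+o(1)}{\beta^d}.
\]
The implied constant does not depend on $\sigma$ or $\beta$. As $u_0$ is a density point, we can fix
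$\beta$, independently of $\sigma$, so that this proportion is below $1/4$ for large $n$.

Take one of the remaining words $\tau$, and put $\lambda=C_1r^n/h$. For large $n$ we have
$1/H\leq\lambda^{-1/N}/2$. If $c$ is small, then $\lambda\geq X$ and $C_2X^2/\lambda\leq c_1c_3/4$. By
\eqref{e:use} at a point of $\cG$ within $2/H$ of $v$, and by Lemma~\ref{l:slab}(ii),
\[
\mu_\tau(S(\ell_\tau,h))\geq\mu\{y:|v\cdot y+t|\leq h/r^n\}\geq\frac{c_1c_3}{2\lambda}.\qedhere
\]
\end{proof}

\begin{definition}
Let $\zeta<s<\delta$ and let $\cC$ be a set of words. The \emph{weight} of $\cC$ at $\sigma$, with
exponent $s$, is
\[
\wt(\sigma)=\sum_{\tau\in\cC,\ \tau\supseteq\sigma}r^{s(|\tau|-|\sigma|)}.
\]
An extension $\tau$ of $\sigma$ is \emph{safe} if $\wt(\upsilon)<1$ whenever
$\sigma\subseteq\upsilon\subseteq\tau$.
\end{definition}

If $\wt(\sigma)<1$, then $\sigma\notin\cC$ and $\wt(\sigma)=r^s\sum_j\wt(\sigma j)$. Therefore
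\begin{equation}\label{e:wt}
\min_j\wt(\sigma j)\leq r^{\delta-s}\wt(\sigma),\qquad\max_j\wt(\sigma j)\leq r^{-s}\wt(\sigma).
\end{equation}

\begin{lemma}\label{l:safe}
Suppose that \eqref{e:series} diverges and that $\wt(\sigma)<1$. Given $H_0\geq1$, let
\[
W_0=\{x:\|a\cdot x+\theta\|<\psi(|a|)\text{ for some }a\in\Z^d\text{ with }|a|\geq H_0\}.
\]
Then $\sigma$ has a safe extension $\tau$ such that $K_\tau$ lies in $W_0$ and misses any one given
hyperplane. We may take $\tau$ arbitrarily long, with $\wt(\tau)<1/2$.
\end{lemma}

\begin{proof}
We first show that for every word $\sigma$ there is a probability measure $\nu$, on the infinite
extensions of $\sigma$ that belong to $\pi^{-1}(W_0)$, such that
\begin{equation}\label{e:frost}
\nu[\upsilon]\leq C_3\,r^{s(|\upsilon|-|\sigma|)}\qquad(\upsilon\supseteq\sigma).
\end{equation}
Here $[\upsilon]$ is the set of infinite extensions of $\upsilon$, and $C_3$ does not depend on
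$\sigma$.

Apply Lemma~\ref{l:ubiq} with $N'=2/(s-\zeta)$ and $\eps=(s-\zeta)/2$. Put
\[
h_n=\min\Big(cr^n,\ \frac{\psi(2H_n)}{4H_n}\Big),\qquad m_n=h_n^{s-\zeta}r^{-n}.
\]
Since $r^{-n}\asymp H_n^{d+1}$, condensation of \eqref{e:series} gives $\sum m_n=\infty$. If
$h_n<r^{nN'}$, then $m_n\leq r^n$. So we can choose a finite set of large indices $n$, all with
$h_n\geq r^{nN'}$ and $H_n\geq H_0$, over which $m=\sum m_n\geq r^{-\delta|\sigma|}$.

For each of these $n$, let $\nu_n$ give equal mass to the words $\tau$ provided by
Lemma~\ref{l:ubiq}. Within $[\tau]$, let it be proportional to the uniform measure restricted to
$\pi^{-1}(S(\ell_\tau,h_n))$. These slabs lie in $W_0$. Put $\nu=m^{-1}\sum m_n\nu_n$.

Let $y=r^{|\upsilon|}$. If $|\upsilon|\leq n$, then $\nu_n[\upsilon]\leq2y^\delta r^{-\delta|\sigma|}$.
If $|\upsilon|>n$, then the lower bound in Lemma~\ref{l:ubiq} and the thinness of $U$ give
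\[
r^{\delta|\sigma|}m_n\nu_n[\upsilon]\ll m_ny^\delta\,\frac{r^n}{h_n}
\min\Big(1,\Big(\frac{h_n}y\Big)^{1-\eps}\Big)
=y^s\min\Big(\Big(\frac y{h_n}\Big)^{\delta-s},\Big(\frac{h_n}y\Big)^{\eps}\Big).
\]
Since $h_{n+1}\leq r^{1/(d+1)}h_n$, the right side sums over $n$ to $O(y^s)$. Hence
$\nu[\upsilon]\ll y^\delta r^{-\delta|\sigma|}+y^s$, which proves \eqref{e:frost}.

Now let $\wt(\sigma)<1$. By \eqref{e:wt}, we may extend $\sigma$ safely until
$\wt(\sigma)<1/C_3$. The minimal words $\upsilon\supseteq\sigma$ with $\wt(\upsilon)\geq1$ satisfy
\[
\sum_\upsilon\nu[\upsilon]\leq C_3\sum_\upsilon r^{s(|\upsilon|-|\sigma|)}\wt(\upsilon)
\leq C_3\wt(\sigma)<1.
\]
So some infinite extension of $\sigma$ in $\pi^{-1}(W_0)$ passes through none of them. As $W_0$ is
open, it has a safe prefix $\tau$ with $K_\tau\subset W_0$.

Extend $\tau$ safely until its weight is below $r^{sk_0}$. By \eqref{e:wt}, all extensions by $k_0$
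more letters are then safe, and one of them misses the hyperplane. A last use of \eqref{e:wt} makes
the word long and its weight small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:law}]
Suppose that the series diverges. Let $W'$ be $K\cap W(\psi,\theta)$ with countably many hyperplanes
removed. Let $\cC$ be a set of words of length at least $n$ that contains a prefix of every element
of $\pi^{-1}(W')$. If $\wt(\sigma)<1$ for some $\sigma$ of length $n$, then repeated use of
Lemma~\ref{l:safe} produces an element of $\pi^{-1}(W')$ with no prefix in $\cC$. This is impossible,
so
\[
\sum_{\tau\in\cC}r^{s|\tau|}=r^{sn}\sum_{|\sigma|=n}\wt(\sigma)\geq r^{-n(\delta-s)}.
\]
A set of diameter about $r^k$ meets $O(1)$ sets $K_\tau$ with $|\tau|=k$. Letting $n\to\infty$, we get
$\cH^s(W')=\infty$.

Suppose that the series converges and that $K$ has thin slices. Let $N=(d+2)/(s-\zeta)$. Replacing
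$\psi(H)$ by $\max(\psi(H),H^{1-N})$ preserves convergence. For $H$ a power of $2$, put
$h=\psi(H)/H$. By condensation, $\sum_HH^{d+1}h^{s-\zeta}<\infty$. In particular
$H^{-N}\leq h\leq H^{-2}$ for large $H$. Choose $n$ with $rh<r^n\leq h$. By Lemma~\ref{l:cover}, the
points of $K$ that have a solution with $H\leq|a|\leq2H$ are covered by $O(H^{d+1}h^{-\zeta})$ sets of
diameter $O(h)$. The sum of the $s$-th powers of all these diameters is finite, so
$\cH^s(K\cap W(\psi,\theta))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dim}]
For $\psi(H)=H^{-w}$, the series \eqref{e:series} diverges exactly when $s\leq D(w)$. Let $w>d$. The
convergence case, applied to exponents that increase to $w$, gives the upper bound. At $s=D(w)$, the
divergence case with the rational hyperplanes removed shows that $\{x\in K:w(x)\geq w\}$ has infinite
measure. The convergence case shows that $\{x\in K:w(x)>w\}$ is null. This gives the lower bound.

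For $w=d$, the same upper bounds show that $w(x)\leq d$ for $\mu$-almost every $x$. Dirichlet's
theorem and \eqref{e:decay} give the reverse inequality almost everywhere, and $\mu$ is a multiple of
$\cH^\delta|_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:plane}]
By Theorem~\ref{t:law}, it suffices to find admissible subsets of $K$ with dimension arbitrarily close
to $\delta$. We follow Peres and Shmerkin~\cite{PS}. Let $\eps>0$. For small $\rho$ there are at least
$\rho^{\eps-\delta}$ compositions of the defining maps, with ratios comparable to $\rho$, whose images
of $K$ are disjoint. By appending one more map where necessary, we may assume that they preserve
orientation. Their linear parts then commute. So their $k$-fold compositions have only polynomially
many linear parts, as a function of $k$. Keep the compositions with the most frequent one. For small
$\rho$ and large $k$, they generate a subset of $K$ with disjoint pieces and dimension at least
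$\delta-2\eps$. If this exceeds $1$, the subset lies in no line and is admissible.
\end{proof}

\section{Effective Hausdorff Dimension and the Exponent of a Linear Form}

Let $\KP$ denote prefix-free complexity, and put $\mathsf c(\sigma)=\KP(\sigma)/\log_2(1/r)$. Suppose
that the maps are computable and that $x=\pi(z)$. The prefix $z|n$ and an approximation to $x$ within
$r^n$ can be computed from each other with $O(\log n)$ extra bits. Hence the effective Hausdorff
dimension of $x$ is $\liminf\mathsf c(z|n)/n$; compare \cite{LM}.

\begin{proof}[Proof of Theorem~\ref{t:eff}]
Let $w'>d$ be rational. For each large power $H$ of $2$, compute $n$ with $r^n\asymp H^{-w'-1}$. List
the words of Lemma~\ref{l:cover} for $\theta=0$ and a large constant $C$, testing the inequality only
up to a factor of $2$. This gives a decidable set $\cC(w')$ with $O(r^{-nD(w')})$ words of each length
$n$. If $w(\pi(z))>w'$, then infinitely many prefixes of $z$ lie in $\cC(w')$.

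Every $\sigma\in\cC(w')$ satisfies $\mathsf c(\sigma)\leq D(w')|\sigma|+O(\log|\sigma|)$. Letting $w'$
increase to $w$ shows that $b\leq D(w)$ is necessary when $w>d$. For $w=d$, it suffices to note that
there are $r^{-n\delta}$ words of length $n$.

The points of effective dimension less than $s$ form an $\cH^s$-null set. The proof of
Theorem~\ref{t:dim} shows that $\{x\in K:w(x)=w\}$ has positive $\cH^{D(w)}$-measure. So the value
$b=D(w)$ is attained.

Now let $b<b'<D(w)$. Choose rationals $w_j$ that decrease strictly to $w$, and increasing rationals
$s_j$ with
\[
\max(b',D(w_j))<s_j<D(w).
\]
For $\psi(H)=H^{-w}$, the series \eqref{e:series} diverges at every $s_j$. We build words
$\sigma_1\subset\sigma_2\subset\cdots$ and decidable sets $\cD_0\subset\cD_1\subset\cdots$, starting
from the empty word and the empty set. At the start of stage $j$ we have
$\mathsf c(\sigma_j)\geq b|\sigma_j|$, and the weight of $\cD_{j-1}$ at $\sigma_j$ with exponent $s_j$
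is less than $1/2$. All weights in stage $j$ use the exponent $s_j$.

\paragraph{Excluding better approximations.}
Form $\cD_j$ by adding to $\cD_{j-1}$ all sufficiently long words of $\cC(w_j)$. Since $s_j>D(w_j)$,
we can keep the weight at $\sigma_j$ below $1/2$. The series that define the weights of $\cD_j$ have
geometric tails, so these weights are computable.

\paragraph{Lowering the complexity.}
By \eqref{e:wt}, a word of weight below $1/2$ has a one-letter extension of weight below $1/2$, and a
search finds one. This gives a computable infinite extension of $\sigma_j$. Along it,
$\mathsf c(\tau)/|\tau|$ tends to $0$. Stop at the first $\tau_j\supseteq\sigma_j$ with
$\mathsf c(\tau_j)\leq(b+1/j)|\tau_j|$. One letter changes complexity by $O(1)$. So every word $\tau$
from $\sigma_j$ to $\tau_j$ satisfies $\mathsf c(\tau)\geq b|\tau|-O(1)$.

\paragraph{Inserting an approximation.}
Let $\tau_j^*$ be a shortest program for $\tau_j$, and put
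\[
\mathcal L_j=\{\tau_j\upsilon:\KP(\upsilon\mid\tau_j^*)<b'|\upsilon|\log_2(1/r)-C\}.
\]
By Kraft's inequality, the weight of $\mathcal L_j$ at $\tau_j$ is at most $2^{-C}/(1-r^{s_1-b'})$.
We fix $C$, independently of $j$, so that this is below $1/2$. Apply Lemma~\ref{l:safe} at $\tau_j$ to
$\cD_j\cup\mathcal L_j$, with $\theta=0$, $H_0=j$ and the $j$-th rational hyperplane. Let
$\sigma_{j+1}$ be the resulting safe extension. By symmetry of information \cite{DH}, every prefix
$\tau_j\upsilon$ of $\sigma_{j+1}$ satisfies
\[
\mathsf c(\tau_j\upsilon)\geq b|\tau_j|+b'|\upsilon|-O\big(\log(2+|\tau_j\upsilon|)\big),
\]
with a constant independent of $j$. Taking $\sigma_{j+1}$ long enough gives
$\mathsf c(\sigma_{j+1})\geq b|\sigma_{j+1}|$. Its weight is below $1/2$, and raising the exponent to
$s_{j+1}$ cannot increase it. So the next stage can begin.

\paragraph{Verification.}
Let $z$ be the union of the words $\sigma_j$, and let $x=\pi(z)$. We have
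$\mathsf c(z|n)\geq bn-O(\log n)$ for all $n\geq2$, and $\mathsf c(\tau_j)\leq(b+1/j)|\tau_j|$ for all
$j$. So $x$ has effective Hausdorff dimension $b$. The point $x$ lies in $W(\psi,0)$ and on no
rational hyperplane, so $w(x)\geq w$. No prefix of $z$ beyond $\sigma_j$ belongs to $\cD_j$. Hence
only finitely many prefixes belong to $\cC(w_j)$, and $w(x)\leq w_j$ for every $j$. Therefore
$w(x)=w$.
\end{proof}

\end{document}
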